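\documentclass[11pt, oneside, reqno]{amsart}
\usepackage{amsmath,amssymb,bm,a4wide}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}{Claim}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\newtheorem*{conjecture}{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\sa}{\mathsf{a}}
\newcommand{\sbb}{\mathsf{b}}
\newcommand{\lw}[2]{\genfrac{[}{]}{0pt}{1}{#1}{#2}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
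\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Image}{Im}
\DeclareMathOperator{\Fl}{Fl}
\DeclareMathOperator{\Crit}{Crit}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Semicanonical bases and characteristic cycles]{The semicanonical basis is not the basis of characteristic cycles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
It has been expected that the transition matrix between the canonical and the semicanonical basis is given, up to signs, by the multiplicities in the characteristic cycles of Lusztig's perverse sheaves. We prove this for every component of the nilpotent variety whose generic module is gradable. This covers all rigid components, hence all cluster monomials, and all components in type $A_n$ with $n\le 5$. We then show that the statement is false in general, by a counterexample for the Kronecker quiver with five extra vertices.
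\end{abstract}

\maketitle

\section{Introduction}

\subsection{About this subject}
Let $\mathfrak n$ be a maximal nilpotent subalgebra of a symmetric Kac--Moody algebra, with Chevalley generators $f_i$. An element $\varphi$ of the graded dual of $U(\mathfrak n)$ is a function on the corresponding unipotent group. Its pullback along a product of one-parameter subgroups is
\begin{equation}\label{eq:feigin}
\varphi\bigl(\exp(t_1f_{i_1})\cdots\exp(t_\ell f_{i_\ell})\bigr)=\sum_{a_1,\dots,a_\ell}\varphi\bigl(f_{i_1}^{(a_1)}\cdots f_{i_\ell}^{(a_\ell)}\bigr)\,t_1^{a_1}\cdots t_\ell^{a_\ell}.
\end{equation}
For a reduced word, the Chamber Ansatz \cite{BFZ,BZ} expresses the $t_k$ through twisted minors and turns \eqref{eq:feigin} into a cluster expansion. Oya \cite{Oya} proved the quantum Chamber Ansatz, using a twist automorphism which preserves the dual canonical basis. He also raised the question of a categorical explanation, like the one given at $q=1$ by Gei\ss, Leclerc and Schr\"oer \cite{GLS12}.

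The two settings come with different bases, and with different meanings for the coefficients in \eqref{eq:feigin}. For the dual canonical basis the coefficients are multiplicities of simple perverse sheaves. For the dual semicanonical basis, which is the basis in \cite{GLS12}, they are Euler characteristics of varieties of flags in modules over the preprojective algebra. This paper is about the conjecture which is meant to connect the two.

\subsection{The microlocal conjecture}
Let $Q$ be an acyclic quiver for $\mathfrak n$, let $E_V$ be one of its representation spaces, and let $\Lambda_V\subset T^*E_V$ be Lusztig's nilpotent variety. An element $f\in U(\mathfrak n)$ of weight $\dim V$ defines a constructible function on $\Lambda_V$ \cite{Lus00}. Write $h_f$ for its restriction to $E_V$. Each irreducible component $Z$ of $\Lambda_V$ gives two linear forms:
\begin{itemize}
\item $\rho_Z(f)$ is the value of the function at a general point of $Z$;
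\item $m_Z(f)$ is the multiplicity of $Z$ in the characteristic cycle of $h_f$, with the sign fixed in subsection \ref{ss:micro}.
\end{itemize}
The $\rho_Z$ form the dual semicanonical basis. On an element of the canonical basis, $m_Z$ is, up to sign, the multiplicity of $Z$ in the characteristic cycle of the corresponding simple perverse sheaf (Appendix \ref{s:signs}).

\begin{conjecture}
For every component $Z$ we have $\rho_Z=\pm m_Z$.
\end{conjecture}

Lusztig \cite{Lus97} made a conjecture of this kind for Weyl groups and the Steinberg variety. Gei\ss, Leclerc and Schr\"oer \cite[\S1.5]{GLS05} carried it over to Dynkin quivers, and related it to the reducible singular support found by Kashiwara and Saito \cite{KS} in type $A_5$. Deng and Xu \cite{DX} proved it in type $A_2$, and reduced it in type $A$ to the vanishing of the Euler characteristics of certain nearby cycles. Both sides make sense for every $Q$, and Hennecart \cite{Hen} showed that characteristic cycles identify $U(\mathfrak n)$ with the top homology of the nilpotent varieties. In those terms the conjecture says that the semicanonical basis consists, up to signs, of the fundamental classes of the components.

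\subsection{Main results}
Call $(x,\xi)\in\Lambda_V$ \emph{gradable} if the spaces $V_i$ carry $\Z$-gradings for which $x$ has degree $0$ and $\xi$ has degree $1$.

\begin{theoremA}[Theorem \ref{t:gradable}, Corollary \ref{c:rigid}]
If the gradable points are dense in $Z$, then $\rho_Z=m_Z$. This holds whenever $Z$ has a dense orbit, and for every $Z$ in type $A_n$ with $n\le5$.
\end{theoremA}

It follows that the component attached to a cluster monomial occurs in the singular support of exactly one sheaf of the canonical basis (Corollary \ref{c:cluster}). Nakajima \cite{Nak} proposed this property for components with a dense orbit.

\begin{theoremB}[Theorem \ref{t:counter}]
Let $Q$ have vertices $0,1,\dots,6$, two arrows $0\to1$, and one arrow $r\to1$ for each $r=2,\dots,6$. There are a component $Z$ and two monomials $f,f'$ in the divided powers of the generators such that
\[
\rho_Z(f)=m_Z(f)=1,\qquad \rho_Z(f')\neq m_Z(f').
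\]
In particular $\rho_Z$ and $m_Z$ are not proportional, and the conjecture is false.
\end{theoremB}

The quiver in Theorem B is wild. We do not settle the conjecture for all Dynkin quivers, nor Lusztig's conjecture for Weyl groups.

Both proofs start from the fact that $\rho_Z-m_Z$, evaluated on a monomial, is an integral of Euler characteristics of Milnor fibers over a variety of flags. This is also the starting point of \cite{DX}. A grading makes the integral vanish. For Theorem B we find a rigid module over the Kronecker quiver for which the integrand is nonzero on a $5$-dimensional set of flags. The five extra vertices then cut this set down to finitely many points. The local source of the failure is a $7$-dimensional module at which the Hessian of a potential has odd rank. It was suggested by the counterexample of F.~Giovenzana, L.~Giovenzana, Graffeo and Lella to the parity conjecture for Hilbert schemes \cite{GGGL}; see also \cite{JKS}. We do not use the results of those papers.

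\subsection{Notation}
\begin{itemize}
\item[(1)] All varieties and schemes are over $\C$. We write $\chi$ for the Euler characteristic with compact supports, and $\int_Xh\,d\chi$ for the integral of a constructible function $h$.
\item[(2)] A \emph{general} point is a point of a suitable dense open subset.
\item[(3)] For a function $W$ on a smooth variety, $\Crit(W)$ is the scheme defined by $dW=0$.
\end{itemize}

\section{Preliminaries}

\subsection{Flags and the semicanonical basis}
Let $Q$ be a finite quiver without oriented cycles, with vertex set $I$. For an $I$-graded space $V$ put
\[
E_V=\bigoplus_{i\to j}\Hom(V_i,V_j),\qquad G_V=\prod_iGL(V_i),\qquad \mathfrak g_V=\operatorname{Lie}G_V.
\]
The trace identifies $E_V^*$ with the space of maps along the reversed arrows. The moment map is given by $\langle\mu(x,\xi),\gamma\rangle=\langle\xi,\gamma\cdot x\rangle$ for $\gamma\in\mathfrak g_V$. The points $M=(x,\xi)$ of $\mu^{-1}(0)$ are modules over the preprojective algebra, and the nilpotent ones form $\Lambda_V$. This variety is Lagrangian \cite{Lus91}. Each component $Z$ is therefore the closure of the conormal bundle of a smooth irreducible $G_V$-stable subvariety $S\subset E_V$.

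\begin{definition}
A \emph{type} is a sequence $\tau=((i_1,a_1),\dots,(i_\ell,a_\ell))$ with $\sum_ka_k\alpha_{i_k}=\dim V$. Put $f^\tau=f_{i_1}^{(a_1)}\cdots f_{i_\ell}^{(a_\ell)}$. Let $F_\tau$ be the variety of graded flags $0=U_0\subset\dots\subset U_\ell=V$ with $\dim U_k/U_{k-1}=a_k\alpha_{i_k}$. The $x\in E_V$ which preserve a flag $U$ form a subspace $\cV_U$, and $\cV_U^\perp$ consists of the $\xi$ which preserve $U$. Set
\[
\widetilde E_\tau=\{(x,U)\mid x\in\cV_U\}\xrightarrow{\ \pi\ }E_V,\qquad
\Fl_\tau(x,\xi)=\{U\in F_\tau\mid x\in\cV_U,\ \xi\in\cV_U^\perp\}.
\]
We regard $\Fl_\tau(x,\xi)$ as a closed subscheme of $F_\tau$.
\end{definition}

The function on $\Lambda_V$ attached to $f^\tau$ is $M\mapsto\chi(\Fl_\tau(M))$ \cite{Lus00}. Hence $\rho_Z(f^\tau)=\chi(\Fl_\tau(M))$ for general $M\in Z$, and $h_{f^\tau}=\pi_*1$.

It is convenient to specify a type by \emph{layers}. Given dimension vectors $d_1\le\dots\le d_n=\dim V$, refine each step by adding the vertices one at a time, the target of each arrow before its source. For the resulting type $\tau$, the scheme $\Fl_\tau(x,\xi)$ parametrizes graded flags $0=U_0\subset\dots\subset U_n=V$ with
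\begin{equation}\label{eq:layers}
\dim U_j=d_j,\qquad xU_j\subset U_j,\qquad \xi U_j\subset U_{j-1}.
\end{equation}

\subsection{Milnor fibers}
For a regular function $W$ on a smooth variety $X$, let $\delta_W(p)$ be the Euler characteristic of the Milnor fiber of $W-W(p)$ at $p$. This is a constructible function, equal to $1$ outside $\Crit(W)$.

\begin{proposition}\label{p:milnor}
\begin{itemize}
\item[(1)] If $\C^\times$ acts on $X$, fixes a critical point $p$, and multiplies $W$ by $t^{\pm1}$, then $\delta_W(p)=0$.
\item[(2)] On $\Crit(W)$ we have $1-\delta_W=(-1)^{\dim X}\nu$, where $\nu$ is the Behrend function. The function $\nu$ depends only on the scheme $\Crit(W)$. Under a smooth morphism of relative dimension $n$, the Behrend function of the source is $(-1)^n$ times the pullback of that of the target.
\item[(3)] Let $X\to B$ be a morphism to a smooth irreducible variety. For general $b\in B$, the fiber $X_b$ is smooth and $\delta_{W|X_b}=\delta_W$ on $X_b\cap W^{-1}(0)$.
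\end{itemize}
\end{proposition}

\begin{proof}
(1) Take a ball around $p$ which is invariant under the unit circle. The circle action trivializes the Milnor fibration, so the monodromy is the identity. At a critical point the Lefschetz number of the monodromy is zero \cite{AC}.

(2) See \cite[\S1]{Beh}. The formula for a critical locus is due to Parusi\'nski and Pragacz \cite{PP}.

(3) Choose a Whitney stratification of $W^{-1}(0)$ which satisfies Thom's condition $a_W$. By generic smoothness, $X_b$ is smooth and transverse to all strata. By Thom's isotopy lemma, the Milnor fibers of $W$ and of $W|_{X_b}$ are then homotopy equivalent.
\end{proof}

\subsection{Microlocal multiplicities}\label{ss:micro}
A constructible function $h$ on $E_V$ is a linear combination of local Euler obstructions of irreducible closed subvarieties. Let $m_Z(h)$ be the coefficient of the Euler obstruction of $\overline S$. The multiplicity of $Z$ in the characteristic cycle of $h$ is $(-1)^{\dim S}m_Z(h)$. We put $m_Z(f)=m_Z(h_f)$.

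Stratified Morse theory computes this number as follows \cite{GM}, \cite[Chapter 5]{Sch}. Let $(x,\xi)\in Z$ be general, let $N$ be any linear complement of $T_xS$ in $E_V$, and put $g(x')=\langle\xi,x'-x\rangle$. Then
\begin{equation}\label{eq:morse}
m_Z(h)=h(x)-\int_{B\cap(x+N)\cap g^{-1}(\epsilon)}h\,d\chi,
\end{equation}
where $B$ is a small closed ball around $x$ and $\epsilon\ne0$ is much smaller than its radius.

\begin{proposition}\label{p:difference}
Fix a type $\tau$. Let $M=(x,\xi)\in Z$ be general, and put $X=\pi^{-1}(x+N)$ and $W=g\circ\pi$. Then $X$ is smooth and equidimensional near $\pi^{-1}(x)$, the critical points of $W$ in $\pi^{-1}(x)$ are the points of $\Fl_\tau(M)$, and
\[
\rho_Z(f^\tau)-m_Z(f^\tau)=\int_{\Fl_\tau(M)}\delta_W\,d\chi .
\]
\end{proposition}

\begin{proof}
At $(x,U)$ the image of $d\pi$ is $\cV_U+\mathfrak g_V\cdot x$. Stratify $\pi^{-1}(S)$ by smooth varieties and apply generic smoothness. This shows that, for general $x\in S$, the image contains $T_xS$ for every $U$. So $\pi$ is transverse to $x+N$ along $\pi^{-1}(x)$.

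The covector $\xi$ kills $T_xS$, which contains $\mathfrak g_V\cdot x$. Hence $(x,U)$ is critical for $W$ if and only if $\xi$ kills the image of $d\pi$, that is, $\xi\in\cV_U^\perp$. Finally, nearby cycles commute with the proper map $\pi$. So \eqref{eq:morse} gives $m_Z(f^\tau)=\int_{\pi^{-1}(x)}(1-\delta_W)\,d\chi$, and the integrand vanishes outside $\Fl_\tau(M)$.
\end{proof}

\section{Gradable components}

\begin{theorem}\label{t:gradable}
If the gradable points are dense in $Z$, then $\rho_Z=m_Z$.
\end{theorem}

\begin{proof}
Fix $\tau$ and choose a gradable $M=(x,\xi)\in Z$ to which Proposition \ref{p:difference} applies. The grading gives a cocharacter $\lambda$ of $G_V$ with $\lambda(t)x=x$ and $\lambda(t)\xi=t\xi$. The space $T_xS$ is $\lambda$-stable, so we can choose $N$ to be $\lambda$-stable. Then $\C^\times$ acts on $X$, preserves $\Fl_\tau(M)$, and multiplies $W$ by $t^{-1}$. The function $\delta_W$ is invariant, so its integral over $\Fl_\tau(M)$ equals its integral over the fixed locus. There it vanishes by Proposition \ref{p:milnor}(1).
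\end{proof}

\begin{corollary}\label{c:rigid}
We have $\rho_Z=m_Z$ if $Z$ has a dense $G_V$-orbit, and for all $Z$ if $Q$ is of type $A_n$ with $n\le5$.
\end{corollary}

\begin{proof}
Let $M=(x,\xi)$ lie in a dense orbit. Scaling $\xi$ preserves $Z$, and hence this orbit. So the group
\[
H=\{(\gamma,t)\in G_V\times\C^\times\mid \gamma x=x,\ \gamma\xi=t\xi\}
\]
is an extension of $\C^\times$ by the connected group $\Aut(M)$. A maximal torus of $H$ is an extension of $\C^\times$ by a maximal torus of $\Aut(M)$. This extension of tori splits, and a splitting is a grading of $M$.

In type $A_n$ with $n\le5$, every module over the preprojective algebra is the push-down of a module over its $\Z$-covering \cite[\S9]{GLS05}. That is, every module is gradable. For a tree this does not depend on the orientation, because the grading can be shifted on one side of any edge.
\end{proof}

\begin{corollary}\label{c:cluster}
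Suppose that $\rho_Z$ is a cluster monomial in the coordinate ring of a unipotent subgroup $N(w)$. Then exactly one simple perverse sheaf of the canonical basis has $Z$ in its singular support, and the multiplicity is one.
\end{corollary}

\begin{proof}
By \cite{GLS11}, $Z$ has a dense orbit, so $m_Z=\rho_Z$. By \cite{GLS13,KKKO}, $\rho_Z$ belongs to the dual canonical basis at $q=1$. Thus $m_Z$ takes the value $1$ on one element of the canonical basis and $0$ on the others. Now apply Lemma \ref{l:signs}.
\end{proof}

\section{A potential in type $A_3$}\label{s:potential}
This section contains the local computation behind the counterexample. Let $\Pi$ be the preprojective algebra of type $A_3$. It has arrows $\sa\colon1\to2$ and $\sbb\colon2\to3$, reversed arrows $\sa^*,\sbb^*$, and relations
\[
\mu_1=-\sa^*\sa,\qquad \mu_2=\sa\sa^*-\sbb^*\sbb,\qquad \mu_3=\sbb\sbb^*.
\]
Fix a graded space $L=L_1\oplus L_2\oplus L_3$ of dimension $(2,3,2)$. The group $G_L=\prod_jGL(L_j)$ has dimension $17$. On the space of all $z=(\sa,\sa^*,\sbb,\sbb^*)$ and $y=(y_j)\in\bigoplus_j\End(L_j)$, consider the function
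\[
\Phi(z,y)=\sum_{j}\tr\bigl(y_j\,\mu_j(z)\bigr).
\]
The scheme $C=\Crit(\Phi)$ is defined by $\mu_j(z)=0$ and $[y,z]=0$. So it is the scheme of $\Pi[y]$-module structures on $L$.

Call $(z,y)\in C$ \emph{gradable} if $L$ has a grading in which $\sa,\sbb,y$ have degree $0$ and $\sa^*,\sbb^*$ have degree $1$. Such a grading gives a $\C^\times$-action which fixes $(z,y)$ and multiplies $\Phi$ by $t^{-1}$. Hence $\delta_\Phi=0$ at gradable points.

We write modules by their Loewy layers. Put $T=S_2\oplus\lw{1\,3}{2}\oplus\lw{2}{1\,3}$, which has dimension $(2,3,2)$. Let $\Sigma_C\subset C$ be the set of $(z,y)$ such that $z\cong T$ and $y$ has a single eigenvalue.

\begin{proposition}\label{p:potential}
The set $\Sigma_C$ is irreducible of dimension $15$. On a dense open subset of $\Sigma_C$, the function $\delta_\Phi$ is a constant $c\equiv2\pmod4$, and the $\Pi[y]$-module is cyclic. On $C\setminus\Sigma_C$, the function $\delta_\Phi$ vanishes outside a $G_L$-stable subset of dimension at most $14$.
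\end{proposition}

\begin{proof}
We establish three claims.

\begin{claim}\label{cl:stable}
Let $(z,y)\in C$, and let $k\in\End_\Pi(z)$ factor through a projective module. Then $\delta_\Phi(z,y+k)=\delta_\Phi(z,y)$.
\end{claim}

\begin{proof}[Proof of Claim \ref{cl:stable}]
The following identities hold for every $z$, whether or not it satisfies the relations:
\begin{gather*}
\sbb\sa\mu_1+\sbb\mu_2\sa+\mu_3\sbb\sa=0,\qquad
\mu_1\sa^*\sbb^*+\sa^*\mu_2\sbb^*+\sa^*\sbb^*\mu_3=0,\\
\sa\mu_1\sa^*+\sa\sa^*\mu_2+\mu_2\sbb^*\sbb+\sbb^*\mu_3\sbb=0.
\end{gather*}
Take linear maps $\psi\colon L_3\to L_1$, $\psi\colon L_1\to L_3$ and $\psi\colon L_2\to L_2$, and put respectively
\[
k_\psi(z)=(\psi\sbb\sa,\ \sa\psi\sbb,\ \sbb\sa\psi),\quad
(\sa^*\sbb^*\psi,\ \sbb^*\psi\sa^*,\ \psi\sa^*\sbb^*),\quad
(\sa^*\psi\sa,\ \psi\sa\sa^*+\sbb^*\sbb\psi,\ \sbb\psi\sbb^*).
\]
The identities give $\Phi(z,k_\psi(z))=0$. So $(z,y)\mapsto(z,y+k_\psi(z))$ is an automorphism which preserves $\Phi$.

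On the indecomposable projective $P_j$, let $\psi_j$ send the longest path to the generator and the other paths to zero. Then $k_{\psi_j}$ is the identity of $P_j$. Hence, if $k=k'k''$ factors through $P_j$, we have $k=k_\psi(z)$ for $\psi=k'\psi_jk''$. Every $k$ as in the claim is a sum of such maps.
\end{proof}

\begin{claim}\label{cl:graded}
Let $(z,y)\in C\setminus\Sigma_C$. Suppose that each generalized eigenspace of $y$ has at most three indecomposable summands as a $\Pi$-module. Then $\delta_\Phi(z,y)=0$.
\end{claim}

\begin{proof}[Proof of Claim \ref{cl:graded}]
The algebra $\Pi$ has nine non-projective indecomposable modules \cite{GLS05}. In the stable Auslander--Reiten quiver they lie in six columns:
\[
\begin{array}{c|cccccc}
\text{column}&0&1&2&3&4&5\\\hline
\text{modules}&S_2&\lw12,\ \lw32&\lw{1\,3}{2}&S_1,\ S_3&\lw{2}{1\,3}&\lw21,\ \lw23
\end{array}
\]
The irreducible maps go from each column to the next one modulo $6$. The stable category is the cluster category of type $A_3$. So each nonzero stable $\Hom$ space between these modules is spanned by a single composite of $0$, $1$ or $2$ irreducible maps. We call this number the \emph{length} of the map.

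Grade the modules as follows. The factor $S_1$ is in degree $0$, and the factor $S_3$ is in degree $-1$. The factor $S_2$ is in degree $0$ in columns $0,1,2$, and in degree $-1$ in columns $4,5$. Then $\sa,\sbb$ have degree $0$ and $\sa^*,\sbb^*$ have degree $1$. The irreducible maps have degree $0$, except those from column $5$ to column $0$, which have degree $1$.

Decompose one generalized eigenspace into indecomposables. By Claim \ref{cl:stable} we may discard the components of $y$ which involve a projective summand. We may also replace every other component by a multiple of the spanning composite, or by zero if it is stably zero. Form the graph whose vertices are the summands and whose edges are the nonzero components. We can shift the gradings of the summands so that $y$ has degree $0$, provided that the signed sum of the degrees vanishes around every cycle of this graph.

Around a cycle, the signed sum of the lengths is $6$ times the signed sum of the degrees. A simple cycle has at most three edges, each of length at most $2$. So the only possible obstruction is an oriented triangle of maps of length $2$. Its vertices lie in columns $0,2,4$ or in columns $1,3,5$.

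In the first case the eigenspace is $T$. It is then all of $L$, and $(z,y)\in\Sigma_C$, which we have excluded. In the second case the triangle is $\lw12\to S_1\to\lw21\to\lw12$ or its mirror image. These have dimension vectors $(3,2,0)$ and $(0,2,3)$, which do not fit in $L$. So the modified point is gradable.
\end{proof}

\begin{claim}\label{cl:odd}
At a general point of $\Sigma_C$ we have $\delta_\Phi\equiv2\pmod 4$, and the module is cyclic.
\end{claim}

\begin{proof}[Proof of Claim \ref{cl:odd}]
Choose bases $u_2,u_3$ of $L_1$, $\ v_0,v_1,v_2$ of $L_2$, and $w_{-1},w_0$ of $L_3$. Give each vector the degree shown by its subscript. Consider the $20$-dimensional linear space of the following $(z,y)$:
\begin{align*}
\sa u_2&=Av_2+\alpha_1v_0,&\sa u_3&=\alpha_2v_1,\\
\sa^*v_0&=A^*u_3,&\sa^*v_1&=\alpha_2^*u_2,&\sa^*v_2&=\alpha_1^*u_3,\\
\sbb v_0&=Bw_0,&\sbb v_1&=\beta_2w_{-1},&\sbb v_2&=\beta_1w_0,\\
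\sbb^*w_{-1}&=B^*v_2+\beta_1^*v_0,&\sbb^*w_0&=\beta_2^*v_1,\\
yv_0&=Y_1v_1,&yv_1&=Y_2v_2+\kappa_2v_0,&yv_2&=\kappa_3v_1,\\
yu_2&=Y_3u_3,&yu_3&=\kappa_1u_2,\\
yw_{-1}&=Y_4w_0,&yw_0&=\kappa_4w_{-1}.
\end{align*}
Let $p$ be a point where $A=A^*=B=B^*=1$, the twelve Greek coordinates vanish, and $Y_1Y_2(Y_3-Y_4)\ne0$. Its $\Pi$-module is $T$, with summands $\langle v_1\rangle$, $\langle u_2,w_{-1},v_2\rangle$ and $\langle v_0,u_3,w_0\rangle$. The $\Pi[y]$-module is generated by $u_2+v_0+w_{-1}$. Being cyclic is an open condition, so the second assertion follows.

The radical of $\End_\Pi(T)$ is spanned by the four maps with coefficients $Y_1,\dots,Y_4$ and by the map $v_0\mapsto v_2$. The last map factors through $P_3$. Adding a scalar to $y$ does not change $\Phi$. By Claim \ref{cl:stable}, it is therefore enough to prove $\delta_\Phi(p)\equiv2\pmod4$.

At $p$ the maps $\sa,\sbb$ have degree $0$, the maps $\sa^*,\sbb^*$ have degree $3$, and $y$ has degree $1$. This gives a linear $\C^\times$-action which fixes $p$ and multiplies $\Phi$ by $t^{-4}$. The group of fourth roots of unity acts on the Milnor fiber, and it acts freely outside the fixed locus of $-1$. In the ambient space, the fixed locus of $-1$ is the space displayed above. So, modulo $4$, we may compute $\delta_\Phi(p)$ after restricting $\Phi$ to that space. The restriction is
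\begin{align*}
&-\kappa_1(A\alpha_1^*+A^*\alpha_1)+\kappa_2(A^*\alpha_2-B\beta_2^*)+\kappa_3(A\alpha_2^*-B^*\beta_2)+\kappa_4(B^*\beta_1+B\beta_1^*)\\
&\qquad+Y_1(\alpha_1\alpha_2^*-\beta_1^*\beta_2)+Y_2(\alpha_1^*\alpha_2-\beta_1\beta_2^*)-Y_3\alpha_2\alpha_2^*+Y_4\beta_2\beta_2^*.
\end{align*}
This is a family of quadratic forms in the Greek coordinates. Near $p$ we can rescale the basis so that $A=A^*=B=B^*=1$. The coefficients of $\kappa_1,\dots,\kappa_4$ are independent linear forms. On their common kernel the second line becomes
\[
Y_1\sigma\alpha_2^*-Y_2\sigma\alpha_2+(Y_4-Y_3)\alpha_2\alpha_2^*,\qquad\text{where }\sigma=\alpha_1+\beta_1.
\]
This form has rank $3$, so the family has constant rank $8+3=11$ near $p$. The restricted function is thus locally a sum of $11$ squares. Its Milnor fiber is homotopy equivalent to $S^{10}$, which has Euler characteristic $2$.
\end{proof}

We can now finish the proof. There are finitely many isomorphism classes of $\Pi$-modules $z$ of dimension $(2,3,2)$. Over each orbit, $C$ is a vector bundle with fiber $\End_\Pi(z)$, so this part of $C$ has dimension $\dim G_L=17$.

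The algebra $\End_\Pi(z)$ surjects onto a product of matrix algebras, one for each isotypic part of $z$. The number of summands in a generalized eigenspace of $y$ is the multiplicity of the eigenvalue in the image of $y$ in this product. A multiplicity of at least $4$ is a condition of codimension at least $3$. Together with Claim \ref{cl:graded}, this proves the last assertion.

For $z=T$, the $y$ with a single eigenvalue form a linear subspace of codimension $2$. So $\Sigma_C$ is irreducible of dimension $15$. The constructible function $\delta_\Phi$ is constant on a dense open subset of $\Sigma_C$, and Claim \ref{cl:odd} gives the remaining assertions.
\end{proof}

\section{The counterexample}

\subsection{A rigid module over the Kronecker quiver}
Let $Q_0$ be the quiver with two arrows $0\to1$, and let $s_0,s_1$ be homogeneous coordinates on $\PP^1$. A coherent sheaf $\mathcal F$ gives a representation
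\[
\Gamma(\mathcal F)=\bigl(H^0(\mathcal F(-1))\rightrightarrows H^0(\mathcal F)\bigr),
\]
where the arrows act by $s_0$ and $s_1$. The preprojective indecomposables are the $\Gamma(\cO(l))$ with $l\ge0$, and the regular representations come from torsion sheaves. On these sheaves $\Gamma$ preserves $\Hom$ and $\Ext^1$.

Put $\cE=\cO(3)^{3}\oplus\cO(5)^{2}\oplus\cO(7)$ and $x=\Gamma(\cE)$. The underlying space $V^0=V_0\oplus V_1$ has dimension $(26,32)$. Let $S$ be the orbit of $x$. For $\theta\in\Hom(\cE,\cE(-2))$, define $\xi_\theta=(s_1\theta,-s_0\theta)\colon V_1\rightrightarrows V_0$. Then $\mu(x,\xi_\theta)=0$. The map $\theta\mapsto\xi_\theta$ is injective, and $\dim\Hom(\cE,\cE(-2))=\dim\Ext^1(\cE,\cE)$ by Serre duality. So this map is an isomorphism onto the conormal space $(T_xS)^\perp$.

Now fix $\theta$ whose components $\cO(3)^3\to\cO(5)^2(-2)$ and $\cO(5)^2\to\cO(7)(-2)$ are surjective constant matrices, and whose component $\cO(3)^3\to\cO(7)(-2)$ is zero. In suitable bases, $\theta$ is a constant nilpotent matrix with Jordan blocks of sizes $1,2,3$. Put $\xi=\xi_\theta$ and $M_0=(x,\xi)$. We have
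\begin{equation}\label{eq:open}
\End(x)\cdot\xi=(T_xS)^\perp .
\end{equation}
Indeed, pairs of surjections form an open orbit of $GL_3\times GL_2\times GL_1$, and every map $\cO(3)^3\to\cO(7)(-2)$ is the composite of $\theta$ with a map $\cO(3)^3\to\cO(5)^2$. So $M_0$ has a dense orbit in $Z_0=\overline{T_S^*E_{V^0}}$, which is a component of $\Lambda_{V^0}$. It is gradable, with the summands $\cO(3+2j)$ in degree $j$. We fix a graded complement $N$ of $T_xS$.

Put $\cK_j=\Ker\theta^j$. This is a direct summand of $\cE$. For $d=(d_1,d_2,d_3)$, let $\tau(d)$ be the type with the four layers
\[
\dim\Gamma(\cK_j)-(d_j,d_j)\quad(j=1,2,3),\qquad \dim V^0.
\]
We use only $d=(0,0,0)$ and $d=(2,3,2)$. In the second case the layers are $(13,16)$, $(20,25)$, $(24,30)$ and $(26,32)$. Let $X$ and $W$ be as in Proposition \ref{p:difference}, for $M_0$ and $\tau(d)$.

\begin{lemma}\label{l:crit}
Near $\pi^{-1}(x)$, the scheme $\Crit(W)$ is equal to $\Fl_{\tau(d)}(M_0)$.
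\end{lemma}

\begin{proof}
The variety $X$ is the zero locus of a transverse section of the bundle $E_{V^0}/\cV$ on $(x+N)\times F_{\tau(d)}$. Introduce a Lagrange multiplier $\xi'\in\cV^\perp$. Then $\Crit(W)$ is the scheme of triples $(n,\xi',U)$ with $n\in N$ such that
\[
x+n\in\cV_U,\qquad \xi'\in\cV_U^\perp,\qquad \xi'|_N=\xi|_N,\qquad \mu(x+n,\xi')=0.
\]
The last two equations are the derivatives along $N$ and along the flag variety. For $n=0$ they force $\xi'=\xi$. It remains to show that $(0,\xi)$ is a reduced isolated solution of these two equations.

A tangent vector $(n,\eta)$ satisfies $\eta|_N=0$ and $\mu(n,\xi)+\mu(x,\eta)=0$. Pairing with $\gamma\in\End(x)$ gives $\langle\gamma\cdot\xi,n\rangle=0$. By \eqref{eq:open}, $n$ lies in $T_xS\cap N=0$. Then $\eta$ kills both $T_xS$ and $N$, so $\eta=0$.
\end{proof}

\begin{lemma}\label{l:sheaves}
The functor $\Gamma$ identifies $\Fl_{\tau(d)}(M_0)$ with the scheme of chains of subsheaves $0=\cU_0\subset\cU_1\subset\cU_2\subset\cU_3\subset\cU_4=\cE$ such that $\theta\,\cU_j\subset\cU_{j-1}(-2)$ for all $j$, and $\cU_j$ has colength $d_j$ in $\cK_j$ for $j\le3$. The sheaf $\cU_j$ is generated by $H^0(\cU_j)$.
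\end{lemma}

\begin{proof}
We work over an arbitrary base scheme. Let $U$ be a flag as in \eqref{eq:layers}. Induction on $j$ gives $U_j\subset\Gamma(\cK_j)$. The quotient $R=(R_0\rightrightarrows R_1)$ is locally free of rank $(d_j,d_j)$.

At a point of the base, a preprojective summand of $R$ would be $\Gamma(\cO(l))$ with $l\le2$. But $\cK_j$ has no nonzero map to such an $\cO(l)$. So $R$ has no preprojective summand. Since its two dimensions agree, it has no preinjective summand either, and it is regular.

Hence $R_0\otimes\cO(-1)\to R_1\otimes\cO$ is injective on every fiber. Its cokernel $\mathcal R$ is a flat family of torsion sheaves of length $d_j$, with $\Gamma(\mathcal R)=R$. The sheaf $\cK_j$ has a resolution of the same form. By the snake lemma, $\cK_j$ surjects onto $\mathcal R$, and the kernel $\cU_j$ is generated by its sections. We have $\Gamma(\cU_j)=U_j$.

Conversely, let $\mathcal R$ be a flat quotient of $\cK_j$ of length at most $3$. Then $\Gamma(\cK_j)\to\Gamma(\mathcal R)$ is surjective, because all summands of $\cK_j(-1)$ have degree at least $2$. The two constructions are inverse to each other.

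Finally, a section $e$ of $\cE(-2)$ lies in $\cU_{j-1}(-2)$ if and only if $s_0e$ and $s_1e$ lie in $\cU_{j-1}(-1)$. Since $\cU_j$ is generated by its sections, the conditions \eqref{eq:layers} become the stated inclusions.
\end{proof}

\begin{proposition}\label{p:integrand}
\begin{itemize}
\item[(1)] For $d=(0,0,0)$, the scheme $\Fl_{\tau(d)}(M_0)$ is a point, and $\delta_W=0$ there.
\item[(2)] For $d=(2,3,2)$, the scheme $\Fl_{\tau(d)}(M_0)$ contains an irreducible closed subset $\Sigma$ of dimension $5$ and a closed subset $\Xi$ of dimension at most $4$ with the following property. The function $\delta_W$ equals $c\ne0$ on $\Sigma\setminus\Xi$, and it vanishes outside $\Sigma\cup\Xi$.
\end{itemize}
\end{proposition}

\begin{proof}
(1) The only flag is $\cU_j=\cK_j$. It is fixed by the grading, so Proposition \ref{p:milnor}(1) applies.

(2) Choose a point $\infty\in\PP^1$. Consider the open subscheme, which we call a chart, on which the sheaves $\cK_j/\cU_j$ are supported in $\PP^1\setminus\{\infty\}=\operatorname{Spec}\C[y]$. Finitely many charts cover $\Fl_{\tau(d)}(M_0)$. On $\operatorname{Spec}\C[y]$ we trivialize $\cE$ as $\C^6\otimes\C[y]$, so that $\theta$ is constant and preserves the grading up to a shift by $1$.

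We pass to $\Pi$-modules by the usual relation between Springer fibers and quiver varieties of type $A$ (compare \cite{Maf}). For $j=1,2,3$ put
\[
B_j=\Ker(\theta^j|_{\C^6})/\Image(\theta^{4-j}|_{\C^6}).
\]
Let $\sa,\sbb$ be induced by the inclusions of the kernels, and let $\sa^*,\sbb^*$ be induced by $\theta$. This makes $B=B_1\oplus B_2\oplus B_3$ a $\Pi$-module. A Jordan block of size $j$ contributes the projective $P_j$, so $B\cong\Pi$.

A chain as in Lemma \ref{l:sheaves} automatically satisfies $\cU_j\supset\Image\theta^{4-j}$. So the chart is the scheme of quotient modules of $B[y]\cong\Pi[y]$ of dimension $(2,3,2)$. In the notation of Section \ref{s:potential}, it is therefore
\[
\{(z,y,v)\in C\times L\mid v\text{ generates }L\}/G_L.
\]
The action of $G_L$ is free. Both the quotient map and the projection to $C$ are smooth. By Lemma \ref{l:crit} and Proposition \ref{p:milnor}(2), we get
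\[
1-\delta_W=\varepsilon\,(1-\delta_\Phi)
\]
on every chart, with one sign $\varepsilon$ which depends only on dimensions.

The scheme $\Fl_{\tau(d)}(M_0)$ is projective, and it is nonempty by Proposition \ref{p:potential}. So it has a point fixed by the grading of $M_0$. At that point $\delta_W=0$. The corresponding $\Pi[y]$-module is gradable, so also $\delta_\Phi=0$. Hence $\varepsilon=1$ and $\delta_W=\delta_\Phi$.

Now apply Proposition \ref{p:potential}. In each chart, $\Sigma_C$ gives an irreducible set of dimension $15+7-17=5$, and the other points with $\delta_W\ne0$ form a set of dimension at most $4$. The $5$-dimensional set consists of quotients supported at a single point, and this point varies over the affine line. So its closure $\Sigma$ is the same for all charts.
\end{proof}

\subsection{Five more vertices}

\begin{theorem}\label{t:counter}
Let $Q$ be obtained from $Q_0$ by adding vertices $r=2,\dots,6$, each with one arrow $r\to1$. There are a component $Z$ and types $\tau,\tau'$ with $\rho_Z(f^{\tau})=m_Z(f^{\tau})=1$ and $\rho_Z(f^{\tau'})\ne m_Z(f^{\tau'})$.
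\end{theorem}

\begin{proof}
Put $d=(2,3,2)$. For a flag $U$ in $M_0$, write $U_{j,1}=U_j\cap V_1$. For $j=1,2,3$, let $\sigma_j$ be the pullback of the Pl\"ucker class under $U\mapsto U_{j,1}$. By Lemma \ref{l:sheaves}, these three subspaces determine $U$. So $\sigma_1+\sigma_2+\sigma_3$ is ample on $\Fl_{\tau(d)}(M_0)$, and its fifth power has positive degree on $\Sigma$. We can therefore choose $j_2,\dots,j_6\in\{1,2,3\}$ with
\begin{equation}\label{eq:positive}
\sigma_{j_2}\cdots\sigma_{j_6}\cdot[\Sigma]>0.
\end{equation}
Let $V_r$ have dimension $\dim V_1/U_{j_r,1}$, which is $16$, $7$ or $2$. Put
\[
V=V^0\oplus\bigoplus_rV_r,\qquad E'=\bigoplus_r\Hom(V_r,V_1),\qquad Z=Z_0\times E'.
\]
Here the reversed maps $V_1\to V_r$ are zero on $Z$. This is the closure of the conormal bundle of $S\times E'$, and it consists of nilpotent modules. So it is a component of $\Lambda_V$. Since $M_0$ has a dense orbit in $Z_0$, the module $M=(M_0,x')$ is general in $Z$ when $x'=(x_r)\in E'$ is general. We use the normal slice $(x+N)\times\{x'\}$.

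We define two types with four layers.
\begin{itemize}
\item The type $\tau$ extends $\tau(0,0,0)$. The spaces $V_r$ enter only in the last layer.
\item The type $\tau'$ extends $\tau(d)$. A line $\ell_r\subset V_r$ enters in layer $j_r$, and the rest of $V_r$ enters in the last layer.
\end{itemize}

Consider $\tau'$. The preimage $\mathcal Y$ of $(x+N)\times E'$ in $\widetilde E_{\tau'}$ is a vector bundle over $X\times\prod_r\PP(V_r)$. Its fiber is given by the linear conditions $x_r(\ell_r)\subset U_{j_r,1}$. The function $g\circ\pi$ on $\mathcal Y$ is the pullback of $W$, so its Milnor fibers have the same Euler characteristics as those of $W$. By Proposition \ref{p:milnor}(3), this remains true on the fiber of $\mathcal Y\to E'$ over a general $x'$. That fiber is the variety to which Proposition \ref{p:difference} applies for $M$.

The fiber of $\Fl_{\tau'}(M)\to\Fl_{\tau(d)}(M_0)$ over $U$ is $\prod_r\PP(x_r^{-1}U_{j_r,1})$. Hence
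\begin{equation}\label{eq:final}
\rho_Z(f^{\tau'})-m_Z(f^{\tau'})=\int_{\Fl_{\tau(d)}(M_0)}\delta_W(U)\prod_{r=2}^6\dim\bigl(x_r^{-1}U_{j_r,1}\bigr)\,d\chi .
\end{equation}
The $r$-th factor is nonzero exactly when $U_{j_r,1}$ meets the image of $x_r$ nontrivially. In the flag variety $F_{\tau(d)}$, this condition defines a general translate of a Schubert divisor of class $\sigma_{j_r}$. By Kleiman's theorem \cite{Kl}, the intersection of the five divisors misses $\Xi$ and meets $\Sigma$ in a finite set. This set is nonempty by \eqref{eq:positive}. By Proposition \ref{p:integrand}(2), the right side of \eqref{eq:final} is $c$ times a positive integer. So it is not zero.

The same argument applies to $\tau$, without the projective spaces and the linear conditions. By Proposition \ref{p:integrand}(1), $\Fl_\tau(M)$ is a point at which the integrand of Proposition \ref{p:difference} vanishes. So $\rho_Z(f^\tau)=m_Z(f^\tau)=1$.
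\end{proof}

\appendix
\section{Comparison with the canonical basis}\label{s:signs}
Lusztig's sheaves can have stalks in degrees of both parities, so their Euler characteristic functions must be compared with the specialization at $q=1$. We include the argument, which is needed only for Corollary \ref{c:cluster} and for the interpretation of the conjecture. Let $P_b$ be the simple perverse sheaf attached to an element $b$ of the canonical basis, and let $\chi(P_b)$ be the function given by the Euler characteristics of its stalks.

\begin{lemma}\label{l:signs}
Specialize $b$ at $q=1$. Then $h_b=\pm\chi(P_b)$. In particular, $|m_Z(b)|$ is the multiplicity of $Z$ in the characteristic cycle of $P_b$.
\end{lemma}

\begin{proof}
Put $n_\tau=\dim\widetilde E_\tau$, and write $f^\tau=\sum_bc_{\tau b}(q)\,b$ in the quantized enveloping algebra. By \cite[Part II]{Lus93}, $c_{\tau b}(q)$ is the graded multiplicity of $P_b$ in $\pi_*\C[n_\tau]$.

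Lusztig's pairing $(f^\tau,f^{\tau'})$ is the Poincar\'e series, shifted by $n_\tau+n_{\tau'}$, of the equivariant Borel--Moore homology of $\widetilde E_\tau\times_{E_V}\widetilde E_{\tau'}$. This variety is stratified by vector bundles over the orbits in $F_\tau\times F_{\tau'}$, so its homology is even. The pairing therefore has the parity of $n_\tau+n_{\tau'}$.

Since the pairing is nondegenerate, the rules $q\mapsto-q$ and $f^\tau\mapsto(-1)^{n_\tau}f^\tau$ define an involution of the integral form. It commutes with the bar involution, and it preserves the pairing up to $q\mapsto-q$. By \cite[Theorem 14.2.3]{Lus93}, it permutes the canonical basis up to signs. It is the identity modulo $2$, so it sends each $b$ to $\varepsilon_bb$ with $\varepsilon_b=\pm1$. Hence $c_{\tau b}(-q)=(-1)^{n_\tau}\varepsilon_bc_{\tau b}(q)$.

Taking Euler characteristics of stalks now gives
\[
\sum_bc_{\tau b}(1)\,h_b=h_{f^\tau}=(-1)^{n_\tau}\sum_bc_{\tau b}(-1)\,\chi(P_b)=\sum_bc_{\tau b}(1)\,\varepsilon_b\,\chi(P_b).
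\]
The monomials $f^\tau$ span $U(\mathfrak n)$, so $h_b=\varepsilon_b\chi(P_b)$.
\end{proof}

\end{document}
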